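\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Homb}{\mathrm{Hom}^\bullet}
\newcommand{\Ext}{\mathrm{Ext}}
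\newcommand{\End}{\mathrm{End}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\too}{\longrightarrow}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Strong exceptional collections in arbitrary characteristic]{Strong exceptional collections on\\ Grassmannians and twisted flag varieties\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kapranov showed that, in characteristic zero, the Grassmannians and the flag varieties of $GL_n$ carry full strong exceptional collections of vector bundles. His collection is not strong in small characteristic. The known characteristic-free substitutes are either exceptional but not strong, or tilting but not exceptional. In this article we prove that Kapranov's theorem nevertheless holds over every field, and even over $\bbZ$. As an application, every twisted flag variety of inner type $A$, over any field, is derived equivalent to a triangular algebra whose diagonal entries are the central simple algebras occurring in its $K$-theory. The main tool is a sequence of mutations which, on any smooth projective variety, turns an exceptional collection satisfying certain degree bounds into a strong one.
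\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Additive invariants of twisted flag varieties}
Let $k$ be a field, $\cF$ a variety of partial flags in $k^n$, and $\gamma$ a Galois $1$-cocycle with values in $PGL_n(k_{\mathrm{sep}})$. Write ${}_\gamma\cF$ and $A_\gamma$ for the corresponding forms of $\cF$ and of the matrix algebra. Write $b_j$ for the number of $j$-dimensional Schubert cells of $\cF$. Building on work of Quillen and of Levine--Srinivas--Weyman \cite{LSW}, Panin \cite{Panin} expressed the algebraic $K$-theory of ${}_\gamma\cF$ in terms of the tensor powers of $A_\gamma$. Tabuada \cite{Tabuada} extended this to an isomorphism
\begin{equation}\label{eq:Panin}
\mathsf E({}_\gamma\cF)\simeq\bigoplus_{j\geq 0}\mathsf E(A_\gamma^{\otimes j})^{\oplus b_j}
\end{equation}
for every \emph{additive invariant} $\mathsf E$. These are the Morita invariant functors on dg categories which do not distinguish a triangular matrix algebra from its diagonal. The most direct explanation of \eqref{eq:Panin} would therefore be that ${}_\gamma\cF$ is derived equivalent to an ordinary triangular algebra with diagonal entries $A_\gamma^{\otimes j}$.

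\subsection*{Kapranov's theorem}
In the split case, such an explanation amounts to a full strong exceptional collection.

\begin{definition}
Let $X$ be a smooth projective $k$-variety. A sequence $(A_1,\ldots,A_r)$ in $\perf(X)$ is an \emph{exceptional collection} if $\Ext^\ast(A_i,A_i)=k$ and $\Ext^\ast(A_j,A_i)=0$ for $j>i$. It is \emph{full} if it generates $\perf(X)$. It is \emph{strong} if $\Ext^p(A_i,A_j)=0$ for all $i,j$ and all $p\neq0$.
\end{definition}

In characteristic zero, Kapranov \cite{Kap84,Kap88} constructed a full strong exceptional collection of vector bundles on $\cF$. On the Grassmannian $\Gr(m,n)$ it consists of Schur functors of the tautological subbundle $\cU$. Blunk \cite{Blunk} descended it to twisted Grassmannians. Kapranov's theorem is the basic case of the expectation that all flag varieties carry such collections; see \cite{KP}.

\subsection*{Positive characteristic}
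Kaneda \cite{Kaneda} proved that Kapranov's collection on $\Gr(m,n)$ remains strong in characteristic $p\geq n-1$. Buchweitz--Leuschke--Van den Bergh \cite{BLV} observed that this fails for small $p$. For example, $\Ext^1(\mathrm{Sym}^2\cU,\Lambda^2\cU)\neq0$ on $\Gr(2,4)$ when $p=2$. They showed, as did Efimov \cite{Efimov} over $\bbZ$, that in general the semisimple blocks of Kapranov's collection are replaced by categories of modular representations of $GL_m$.

This leads to two substitutes for Kapranov's theorem. One is a full exceptional collection which is not strong. The other is a tilting bundle whose indecomposable summands are not exceptional. The usual way of removing higher $\Ext$ groups, by universal extensions \cite{HP}, passes from the first to the second, so it gains strongness by giving up exceptionality.

More recently, Samokhin--van der Kallen \cite{SvdK} constructed full exceptional collections of complexes on all split flag varieties over $\bbZ$. Ananyevskiy--Samokhin \cite{AS} deduced semiorthogonal decompositions for all twisted forms. These results do not assert strongness. To the best of our knowledge, it was not known whether Grassmannians admit any full strong exceptional collection in small characteristic, apart from special cases such as projective spaces and the quadric $\Gr(2,4)$.

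\section{Statement of results}

\begin{theorem}\label{thm:main}
Let $k$ be an arbitrary field and $\cF$ a Grassmannian or, more generally, a variety of partial flags in $k^n$.
\begin{itemize}
\item[(i)] The variety $\cF$ has a full strong exceptional collection of $GL_n$-equivariant vector bundles. The center of $GL_n$ acts on each of them by a character $z\mapsto z^j$, and the weight $j$ occurs exactly $b_j$ times.
\item[(ii)] These bundles can be defined over $\bbZ$, independently of $k$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:twisted}
Let $k$ be an arbitrary field, and let $\cF$ and $\gamma$ be as above. The variety ${}_\gamma\cF$ has a tilting bundle whose endomorphism algebra $B$ is a triangular matrix algebra. The diagonal entries of $B$ are the algebras $A_\gamma^{\otimes j}$, each repeated $b_j$ times.
\end{theorem}

Both theorems rest on a criterion which does not involve group actions. To state it, let $(A_1,\ldots,A_r)$ be an exceptional collection. Using the left mutation functors $L$ (see \S\ref{sec:mutations}), define its \emph{dual objects} and its graded \emph{spaces of arrows} by
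\[
A_j^\circ:=L_{\gen{A_1,\ldots,A_{j-1}}}A_j,\qquad
\Ar(A_i,A_j):=\Homb\big(A_i,L_{\gen{A_{i+1},\ldots,A_{j-1}}}A_j\big)\quad(i<j).
\]
For a graded vector space $U$, we write $U\leq p$ (resp.\ $U\geq p$) if $U$ is concentrated in degrees $\leq p$ (resp.\ $\geq p$). For a perfect complex, the same notation means that all its derived fibers have this property.

\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth projective $k$-variety of dimension $d$, and let $t$ be an integer with $1\leq t\leq d$. Let
\begin{equation}\label{eq:initial}
(E_a,\ldots,E_1,\cO_X,C_1,\ldots,C_s),\qquad 1\leq s\leq a+1,
\end{equation}
be a full exceptional collection of vector bundles. Assume the following.
\begin{itemize}
\item[(a)] The bundles $E_i^\vee$ and $C_j$ are globally generated. The bundles $E_i^\vee$, $C_j$ and $E_i^\vee\otimes C_j$ have no higher cohomology.
\item[(b)] For $i>j$, we have $\Ar(E_i,E_j)\leq1$ and $\Homb(E_i,E_j)\leq t$. For all $i$, we have $E_i^\circ\geq t-d+1$.
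\item[(c)] For $i<j$, we have $2-t\leq\Ar(C_i,C_j)\leq1$.
\end{itemize}
Then a sequence of mutations and shifts, depending only on $a,s,t$, transforms \eqref{eq:initial} into a full \emph{strong} exceptional collection of vector bundles.
\end{theorem}

The idea is as follows. We regard $C_1,\ldots,C_s$ as a window of fixed length. The bundles $E_i$ are mutated through the window one at a time. Each of them then joins the window on the right, while the leftmost member of the window is mutated out. Passing through the window replaces a bundle by a $t$-th cosyzygy, which removes $\Ext$ groups of degree at most $t$. The window changes after every step, and this prevents the groups $\Ext^p(E_i,E_j)$ from reappearing between the new objects. As in Bondal--Polishchuk's work on geometric helices \cite{BP}, the Serre functor is used to show that the new objects are sheaves.

\begin{remark}[Other types]
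We do not treat outer forms of type $A$, nor the other Dynkin types. Theorem~\ref{thm:criterion} holds for arbitrary varieties, but we verify its hypotheses only for Grassmannians.
\end{remark}

\section{Applications}

\subsection*{Twisted flag varieties}
By Theorem~\ref{thm:twisted}, ${}_\gamma\cF$ is derived Morita equivalent to $B$. The inclusion of the diagonal into $B$ then induces an isomorphism \eqref{eq:Panin} for every additive invariant.

\begin{example}[Twisted Grassmann varieties]
Let $A$ be a central simple algebra of degree $n$. Let $X$ be the variety of right ideals of $A$ of reduced dimension $m$. Then $X$ is derived equivalent to a triangular algebra with diagonal $\prod_\lambda A^{\otimes|\lambda|}$, where $\lambda$ runs over the partitions contained in an $m\times(n-m)$ rectangle. This includes the $p$-algebras of degree $p^e$ in characteristic $p$. For $e\geq2$ these lie outside Kaneda's range.
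\end{example}

\subsection*{Quivers}
The endomorphism algebra of the tilting bundle of \cite{BLV,Efimov} is built from Schur algebras, whose Cartan numbers depend on the characteristic. This dependence can be avoided.

\begin{theorem}\label{thm:quiver}
For every flag variety $\cF$ of $GL_n$, there are a finite quiver $\Gamma$ without oriented cycles and an ideal $I\subset\bbZ\Gamma$ with the following properties. The ring $\Lambda:=\bbZ\Gamma/I$ is free as an abelian group, and $\perf(\cF_k)\simeq\perf(\Lambda\otimes k)$ for every field $k$. The Cartan matrix of $\Lambda\otimes k$ is unitriangular and independent of $k$.
\end{theorem}

\subsection*{Flag bundles}

\begin{theorem}\label{thm:bundles}
Let $Y$ be a smooth projective variety over an arbitrary field. If $Y$ has a full strong exceptional collection of vector bundles, then so does every partial flag bundle of a vector bundle on $Y$. In particular, so does every iterated Grassmann bundle.
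\end{theorem}

\medbreak\noindent\textbf{Notations:}
We write $\Homb(F,G)$ for the graded vector space $\Ext^\ast(F,G)$, $U^\ast$ for the graded dual of $U$, and $F^\vee$ for the derived dual of $F$. The triangulated subcategory generated by a set of objects is denoted by $\gen{\cdots}$. We say that an object is \emph{built from} some objects if it is an iterated extension of them, with no further shifts allowed.

\section{Exceptional collections and mutations}\label{sec:mutations}

Let $X$ be a smooth projective $k$-variety of dimension $d$.

\subsection*{Degrees}
The conditions $F\leq p$ and $F\geq p$ are stable under extensions. We have $F\geq p$ if and only if $F^\vee\leq-p$. By Nakayama's lemma, $F\leq p$ holds if and only if the cohomology sheaves of $F$ vanish in degrees $>p$. If $F\geq p$, then $F$ is locally a complex of vector bundles in degrees $\geq p$. Consequently, $F$ is a vector bundle if and only if $0\leq F\leq0$, and
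\begin{equation}\label{eq:degrees}
F\leq p\ \text{ and }\ G\geq q\quad\Longrightarrow\quad\Homb(F,G)\geq q-p.
\end{equation}

\subsection*{Mutations}
We recall some standard facts from \cite{Bondal,BK}. Let $(A_1,\ldots,A_r)$ be an exceptional collection and $\cA:=\gen{A_1,\ldots,A_r}$. Every $F\in\perf(X)$ fits into functorial triangles
\[
\Psi_\cA F\too F\too L_\cA F,\qquad\qquad R_\cA F\too F\too\Phi_\cA F,
\]
with $\Psi_\cA F,\Phi_\cA F\in\cA$, $L_\cA F\in\cA^\perp$ and $R_\cA F\in{}^\perp\!\cA$. For a single object $A$, we have $\Psi_AF=\Homb(A,F)\otimes A$ and $\Phi_AF=\Homb(F,A)^\ast\otimes A$. In general,
\[
L_\cA=L_{A_1}\circ\cdots\circ L_{A_r},\qquad\qquad R_\cA=R_{A_r}\circ\cdots\circ R_{A_1}.
\]
These functors restrict to mutually inverse equivalences between ${}^\perp\!\cA$ and $\cA^\perp$. For all $F$ and $G$,
\begin{equation}\label{eq:adjunction}
\Homb(R_\cA F,G)\simeq\Homb(R_\cA F,L_\cA G)\simeq\Homb(F,L_\cA G).
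\end{equation}

The dual object $A_j^\circ$ is the unique object of $\cA$ with $\Homb(A_i,A_j^\circ)=\delta_{ij}k$ for all $i$. The sequence $(A_r^\circ,\ldots,A_1^\circ)$ is an exceptional collection generating $\cA$. Every exceptional collection is the dual of a unique one, whose members are again characterized by these equalities. If the collection is full, Serre duality gives
\begin{equation}\label{eq:Serre}
R_{\gen{A_{j+1},\ldots,A_r}}A_j\simeq A_j^\circ\otimes\omega_X^{-1}[-d].
\end{equation}
Note that $\Ar(A_i,A_j)$ depends only on the segment $(A_i,\ldots,A_j)$.

\begin{lemma}\label{lem:basic}
Let $F\in\perf(X)$.
\begin{itemize}
\item[(i)] $\Psi_\cA F$ is built from the objects $\Homb(A_i,L_{\gen{A_{i+1},\ldots,A_r}}F)\otimes A_i$.
\item[(ii)] $L_\cA F$ is built from $F$ and the objects $\Homb(A_i,F)\otimes A_i^\circ[1]$.
\item[(iii)] $\Phi_\cA F$ is built from the objects $\Homb(F,A_i^\circ)^\ast\otimes A_i$.
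\item[(iv)] For $i<j$, we have $\Homb(A_j^\circ,A_i^\circ)\simeq\Ar(A_i,A_j)^\ast[-1]$.
\item[(v)] If $\Ar(A_i,A_j)\leq0$ for all $i<j$, then $\Homb(A_i,A_j)\leq0$ for all $i,j$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), factor $F\to L_\cA F$ through the objects $L_{\gen{A_{i+1},\ldots,A_r}}F$ and use the octahedral axiom.

For (ii), apply $L_{\gen{A_1,\ldots,A_{i-1}}}$ to the triangle defining $L_{A_i}F$. This gives triangles
\[
\Homb(A_i,F)\otimes A_i^\circ\too L_{\gen{A_1,\ldots,A_{i-1}}}F\too L_{\gen{A_1,\ldots,A_i}}F.
\]

For (iii), factor $R_\cA F\to F$ through the objects $R_{\gen{A_1,\ldots,A_{i-1}}}F$. By \eqref{eq:adjunction}, $\Homb(R_{\gen{A_1,\ldots,A_{i-1}}}F,A_i)\simeq\Homb(F,A_i^\circ)$.

For (iv), let $Y:=L_{\gen{A_{i+1},\ldots,A_{j-1}}}A_j$. The functor $L_{\gen{A_1,\ldots,A_{i-1}}}$ is fully faithful on $\gen{A_i,\ldots,A_j}$, so the left-hand side is $\Homb(L_{A_i}Y,A_i)$. Now apply $\Homb(-,A_i)$ to the triangle $\Ar(A_i,A_j)\otimes A_i\to Y\to L_{A_i}Y$ and use $\Homb(Y,A_i)=0$.

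For (v), note that by (i) the object $A_j$ is built from $Y$ and the objects $\Ar(A_l,A_j)\otimes A_l$ with $i<l<j$. Apply $\Homb(A_i,-)$ and use induction on $j-i$.
\end{proof}

\begin{lemma}\label{lem:key}
Assume that the $A_i$ are vector bundles and that $\Ar(A_i,A_j)\leq1$ for all $i<j$. Let $F$ be a vector bundle.
\begin{itemize}
\item[(i)] If $\Homb(A_i,F)\leq0$ for all $i$, then $\Homb(A_i,L_{\gen{A_{i+1},\ldots,A_r}}F)\leq0$ for all $i$.
\item[(ii)] If, in addition, $A_i^\vee\otimes F$ is globally generated for some $i$, then $L_\cA F\leq-1$.
\item[(iii)] If $\Homb(F,A_i)\leq0$ for all $i$, and $F^\vee\otimes A_i$ is globally generated for some $i$, then $R_\cA F\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:basic}(ii) to $(A_{i+1},\ldots,A_r)$. It shows that the space in (i) is built from $\Homb(A_i,F)$ and the spaces $\Homb(A_j,F)\otimes\Ar(A_i,A_j)[1]$ with $j>i$. All of these are $\leq0$. This proves (i).

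By (i) and Lemma~\ref{lem:basic}(i), we have $\Psi_\cA F\leq0$. Hence $L_\cA F\leq0$, and its cohomology sheaf in degree zero is the cokernel of $\mathcal H^0(\Psi_\cA F)\to F$. Under the assumption of (ii), the evaluation map $\Hom(A_i,F)\otimes A_i\to F$ is surjective. It factors through $\Psi_\cA F$, so this cokernel vanishes. This proves (ii).

Finally, duality interchanges left and right mutations. By \eqref{eq:adjunction}, the collection $(A_r^\vee,\ldots,A_1^\vee)$ has the same spaces of arrows as $(A_1,\ldots,A_r)$. So (iii) is (ii) for this collection and for $F^\vee$.
\end{proof}

\section{From exceptional to strong exceptional}\label{sec:sliding}

In this section we prove Theorem~\ref{thm:criterion}.

\subsection*{The sequence of mutations}
Set $C_0:=\cO_X$, and define recursively
\begin{align*}
\cW_l&:=\gen{C_l,\ldots,C_{l+s-1}}&&(1\leq l\leq a+1),\\
C_{l+s}&:=R_{\cW_l}E_l[t]&&(1\leq l\leq a),\\
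G_l&:=R_{\cW_{l+1}}C_l[t]&&(0\leq l\leq a).
\end{align*}
For every $0\leq l\leq a$, we obtain two full exceptional collections
\begin{gather}
(E_a,\ldots,E_{l+1},\ C_l,C_{l+1},\ldots,C_{l+s},\ G_{l-1},\ldots,G_0),\tag{$\mathrm I_l$}\\
(E_a,\ldots,E_{l+1},\ C_{l+1},\ldots,C_{l+s},\ G_l,G_{l-1},\ldots,G_0).\tag{$\mathrm{II}_l$}
\end{gather}
Indeed, $(\mathrm I_0)$ is \eqref{eq:initial}. One passes from $(\mathrm I_l)$ to $(\mathrm{II}_l)$ by mutating $C_l$ through $\cW_{l+1}$, and from $(\mathrm{II}_l)$ to $(\mathrm I_{l+1})$ by mutating $E_{l+1}$ through $\cW_{l+1}$. We will show that $(\mathrm{II}_a)$ is a strong collection of vector bundles.

We need two identities. Undoing part of the mutation which defines $C_{i+s}$ gives
\begin{equation}\label{eq:undoC}
L_{\gen{C_{p+1},\ldots,C_{i+s-1}}}C_{i+s}\simeq R_{\gen{C_i,\ldots,C_p}}E_i[t]\qquad(1\leq i\leq a,\ \ i\leq p<i+s).
\end{equation}
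Next, $\gen{E_i,\cW_i}=\gen{\cW_{i+1},G_i}$ for all $i\geq1$. By induction on $l-j$, this gives
\[
\gen{\cW_{l+1},G_l,\ldots,G_{j+1}}=\gen{E_l,\ldots,E_{j+1},\cW_{j+1}}.
\]
Since $L_{\cW_{j+1}}G_j\simeq C_j[t]$, we conclude that
\begin{equation}\label{eq:undoG}
L_{\gen{\cW_{l+1},G_l,\ldots,G_{j+1}}}G_j\simeq L_{\gen{E_l,\ldots,E_{j+1}}}C_j[t]\qquad(0\leq j\leq l\leq a).
\end{equation}

\subsection*{Positivity}
Let $\cV$ be the class of objects built from the objects $C_j[p]$ and $E_i[t+p]$, where $0\leq j\leq s$, $1\leq i\leq a$ and $p\geq0$.

\begin{lemma}\label{lem:V}
Let $F\in\cV$. Then $F\leq0$ and $\Homb(E_i,F)\leq0$ for all $i$. If $F$ is a vector bundle, then $E_i^\vee\otimes F$ is globally generated for all $i$.
\end{lemma}

\begin{proof}
Consider the three conditions $F\leq0$, $\Homb(E_i,F)\leq0$ and $L_{\cO_X}F\leq-1$. They are stable under extensions and under $[1]$. They hold for $C_0,\ldots,C_s$ by (a). They hold for $E_j[t]$ because $\Homb(E_i,E_j)\leq t$, $L_{\cO_X}E_j=E_j$ and $t\geq1$. Hence they hold on $\cV$.

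If $F$ is a vector bundle, the third condition implies that $F$ is globally generated. By (a), so is $E_i^\vee\otimes F$.
\end{proof}

\begin{proposition}\label{prop:induction}
The following hold for every $0\leq l\leq a$.
\begin{itemize}
\item[(1)] $C_{l+s}$ is a vector bundle and belongs to $\cV$.
\item[(2)] If $l\geq1$, then $\Ar(C_p,C_{l+s})\leq0$ for $l\leq p<l+s$.
\item[(3)] $L_{\gen{C_{l+1},\ldots,C_{q-1}}}C_q\geq1-t$ for $l+1\leq q\leq l+s$.
\item[(4)] In the collection $(C_{l+1},\ldots,C_{l+s},G_l,\ldots,G_0)$, every space of arrows whose target is one of the $G_j$ is $\leq0$.
\item[(5)] $G_l$ is a vector bundle.
\end{itemize}
\end{proposition}

\begin{proof}
We argue by induction on $l$, and assume that all five items hold for the smaller indices. For $l=0$, items (1) and (2) are trivial, and the argument starts with item (3).

\smallskip\noindent\emph{Item (1), upper bound.}
For $l\leq p<l+s$, set
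\[
U_p:=\Homb\big(E_l,L_{\gen{C_l,\ldots,C_{p-1}}}C_p\big)^\ast[t-1].
\]
By item (3) for $l-1$ and \eqref{eq:degrees}, we have $U_p\leq0$. By Lemma~\ref{lem:basic}(iii), the object $\Phi_{\cW_l}E_l[t-1]$ is built from the $U_p\otimes C_p$, so it lies in $\cV$. The triangle
\[
\Phi_{\cW_l}E_l[t-1]\too C_{l+s}\too E_l[t]
\]
shows that $C_{l+s}\in\cV$. In particular $C_{l+s}\leq0$.

\smallskip\noindent\emph{Item (1), lower bound.}
Let $\mathcal G:=\gen{G_{l-1},\ldots,G_0}$. It suffices to show that $R_{\mathcal G}C_{l+s}\geq0$ and $\Phi_{\mathcal G}C_{l+s}\geq0$. Apply \eqref{eq:Serre} to the member $E_l$ of $(\mathrm{II}_{l-1})$. Together with (b), this gives
\[
R_{\mathcal G}C_{l+s}\simeq E_l^\circ\otimes\omega_X^{-1}[t-d]\geq1.
\]
By Lemma~\ref{lem:basic}(iii), $\Phi_{\mathcal G}C_{l+s}$ is built from the objects $H_j^\ast\otimes G_j$ with $0\leq j<l$, where
\[
H_j:=\Homb\big(C_{l+s},L_{\gen{G_{l-1},\ldots,G_{j+1}}}G_j\big)\simeq\Homb\big(E_l,L_{\gen{E_{l-1},\ldots,E_{j+1}}}C_j\big).
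\]
This isomorphism comes from \eqref{eq:adjunction} and from \eqref{eq:undoG} for $l-1$. The object $C_j$ is a vector bundle in $\cV$. Hence (b), Lemma~\ref{lem:V} and Lemma~\ref{lem:key}(i) give $H_j\leq0$. The $G_j$ are vector bundles, so $\Phi_{\mathcal G}C_{l+s}\geq0$.

\smallskip\noindent\emph{Item (2).}
Let $Y:=R_{\gen{C_l,\ldots,C_{p-1}}}E_l$. It lies in $\gen{E_l,C_l,\ldots,C_{p-1}}$, so $\Homb(C_p,Y)=0$. Using \eqref{eq:undoC} and \eqref{eq:adjunction}, we obtain
\[
\Ar(C_p,C_{l+s})\simeq\Homb(C_p,R_{C_p}Y)[t]\simeq\Homb(Y,C_p)^\ast[t-1]\simeq U_p\leq0.
\]

\smallskip\noindent\emph{Item (3).}
Suppose first that $q\leq s$. By Lemma~\ref{lem:basic}(i), the object in question is built from $C_q$ and the objects $\Ar(C_p,C_q)\otimes C_p[1]$ with $l<p<q$. These are $\geq1-t$ by (c).

Otherwise $q=i+s$ with $1\leq i\leq l<i+s$. By \eqref{eq:undoC}, the object in question is $R_{\gen{C_i,\ldots,C_l}}E_i[t]$. The members of $(C_i,\ldots,C_l)$ are vector bundles in $\cV$. Their spaces of arrows are $\leq1$: this follows from (c) if the target has index at most $s$, and from item (2) otherwise. By Lemma~\ref{lem:V}, we may apply Lemma~\ref{lem:key}(iii) with $F=E_i$. It gives $R_{\gen{C_i,\ldots,C_l}}E_i\geq1$, as required.

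\smallskip\noindent\emph{Item (4).}
We compute dual objects in the collection $(C_{l+1},\ldots,C_{l+s},G_l,\ldots,G_0)$. Item (3) and \eqref{eq:undoG} give
\[
C_q^\circ\geq1-t,\qquad G_l^\circ\simeq C_l[t],\qquad G_j^\circ\simeq L_{\gen{E_l,\ldots,E_{j+1}}}C_j[t]\leq-t-1\quad(j<l).
\]
The last inequality follows from (b), Lemma~\ref{lem:V} and Lemma~\ref{lem:key}(ii). Since $C_l$ is a vector bundle, \eqref{eq:degrees} yields
\[
\Homb(G_j^\circ,C_q^\circ)\geq1\quad(j\leq l),\qquad\qquad\Homb(G_j^\circ,G_l^\circ)\geq1\quad(j<l).
\]
By Lemma~\ref{lem:basic}(iv), this says that $\Ar(C_q,G_j)\leq0$ and $\Ar(G_l,G_j)\leq0$. The arrows among $G_{l-1},\ldots,G_0$ are covered by the induction hypothesis.

\smallskip\noindent\emph{Item (5).}
Item (3), \eqref{eq:degrees} and Lemma~\ref{lem:basic}(iii) show that $\Phi_{\cW_{l+1}}C_l\leq t-1$. The triangle $\Phi_{\cW_{l+1}}C_l[t-1]\to G_l\to C_l[t]$ then gives $G_l\leq0$.

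For the lower bound, let again $\mathcal G:=\gen{G_{l-1},\ldots,G_0}$. Apply \eqref{eq:Serre} to the member $C_l$ of $(\mathrm I_l)$. This gives
\[
R_{\mathcal G}G_l\simeq\big(L_{\gen{E_a,\ldots,E_{l+1}}}C_l\big)\otimes\omega_X^{-1}[t-d].
\]
By Lemma~\ref{lem:basic}(ii), the object in parentheses is built from $C_l$ and the objects $\Homb(E_i,C_l)\otimes E_i^\circ[1]$ with $i>l$. These are $\geq t-d$, by (b) and because $t\leq d$. Hence $R_{\mathcal G}G_l\geq0$.

By Lemma~\ref{lem:basic}(iii), $\Phi_{\mathcal G}G_l$ is built from the objects $\Ar(G_l,G_j)^\ast\otimes G_j$ with $j<l$. These are $\geq0$ by item (4). Therefore $G_l\geq0$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:criterion}}
Consider the full exceptional collection $(\mathrm{II}_a)$, that is,
\[
(C_{a+1},\ldots,C_{a+s},G_a,\ldots,G_0).
\]
By items (1) and (5) of Proposition~\ref{prop:induction}, it consists of vector bundles. The spaces of arrows with target some $G_j$ are $\leq0$ by item (4). The remaining ones are the $\Ar(C_p,C_q)$ with $a+1\leq p<q\leq a+s$. Here $q\geq a+2>s$, so item (2) with $l=q-s$ shows that they are $\leq0$ as well.

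By Lemma~\ref{lem:basic}(v), there are no $\Ext$ groups of positive degree between members of the collection. There are none of negative degree, because the members are sheaves. Hence the collection is strong. \qed

\section{Schur and Weyl functors on Grassmannians}\label{sec:Grassmann}

Let $X:=\Gr(m,n)$ with $0<m<n$. It has dimension $d=m(n-m)$, and a tautological sequence $0\to\cU\to\cO_X^{\oplus n}\to\cQ\to0$. In this section $\lambda,\mu,\nu$ are partitions with at most $m$ rows and at most $n-m$ columns. We write $\lambda'$ for the transpose of $\lambda$ and $\lambda^c$ for its complement in the rectangle, so that $|\lambda^c|=d-|\lambda|$.

Let $\sS_\lambda$ and $\sW_\lambda$ be the Schur and Weyl functors \cite{ABW}, indexed so that $\sS_{(j)}$ is the symmetric power and $\sW_{(j)}$ the divided power. We have
\begin{equation}\label{eq:complement}
(\sW_\lambda\cU)^\vee\simeq\sS_\lambda(\cU^\vee),\qquad\qquad(\sS_\lambda\cU)^\vee\otimes(\det\cU)^{\otimes(n-m)}\simeq\sW_{\lambda^c}\cU.
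\end{equation}
Let $\cB_j:=\gen{\sW_\lambda\cU:|\lambda|=j}$. We use the following known results, which hold over every field.

\begin{theorem}[Efimov \cite{Efimov}; for (i) and (ii) see also \cite{BLV}]\label{thm:Efimov}
\leavevmode
\begin{itemize}
\item[(i)] The bundles $\sW_\lambda\cU$ form a full exceptional collection. They are ordered by decreasing $|\lambda|$, and by increasing lexicographic order for fixed $|\lambda|$.
\item[(ii)] We have $\sS_\mu\cU\in\cB_{|\mu|}$. If $|\lambda|=|\mu|$, then $\Homb(\sW_\lambda\cU,\sS_\mu\cU)=\delta_{\lambda\mu}k$.
\item[(iii)] For all $\lambda$ and $\mu$, we have
\[
\Homb(\sS_{\lambda'}\cQ,\sS_\mu\cU)\simeq\Homb(\sW_{\lambda'}\cQ,\sW_\mu\cU)\simeq\delta_{\lambda\mu}k[-|\lambda|].
\]
\end{itemize}
\end{theorem}

By the characterization of dual objects recalled in \S\ref{sec:mutations}, this has three consequences.
\begin{itemize}
\item[(D1)] In the collection $(\sW_\lambda\cU)_{|\lambda|=j}$, the dual object of $\sW_\lambda\cU$ is $\sS_\lambda\cU$. In particular, the bundles $\sS_\lambda\cU$ also form a full exceptional collection on $X$.
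\item[(D2)] The bundles $\sS_{\lambda'}\cQ$ form a full exceptional collection, in an order along which $|\lambda|$ increases. Its dual objects are the $\sS_\lambda\cU[|\lambda|]$. Consequently,
\[
\gen{\sS_{\lambda'}\cQ:|\lambda|\leq j}=\gen{\cB_j,\ldots,\cB_0}.
\]
\item[(D3)] In the full collection $(\sW_\lambda\cU)$, the dual object of $\sW_\lambda\cU$ is $\sW_{\lambda'}\cQ\otimes\omega_X[d-|\lambda|]$. This uses Serre duality.
\end{itemize}

\begin{lemma}\label{lem:amplitude}
For all $\lambda$ and $\mu$, we have
\begin{itemize}
\item[(i)] $\Homb(\sW_\lambda\cU,\sS_{\mu'}\cQ)\leq0$;
\item[(ii)] $\Homb(\sW_\lambda\cU,\sW_\mu\cU)\leq|\mu|$;
\item[(iii)] $\Homb(\sS_\lambda\cU,\sS_\mu\cU)\leq d-|\lambda|$.
\end{itemize}
\end{lemma}

\begin{proof}
The bundle $\sS_\lambda(\cU^\vee)\otimes\sS_{\mu'}\cQ$ is the derived direct image of a globally generated line bundle on the variety of complete flags. So (i) follows from Kempf's vanishing theorem \cite[II.4.5]{Jantzen}.

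By (D2) and Lemma~\ref{lem:basic}(iii), the bundle $\sW_\mu\cU$ is built from the objects
\[
\Homb\big(\sW_\mu\cU,\sS_\nu\cU[|\nu|]\big)^\ast\otimes\sS_{\nu'}\cQ,\qquad|\nu|\leq|\mu|.
\]
The graded vector spaces occurring here are $\leq|\nu|$ by \eqref{eq:degrees}. Hence (ii) follows from (i).

By \eqref{eq:complement}, the space in (iii) is isomorphic to $\Homb(\sW_{\mu^c}\cU,\sW_{\lambda^c}\cU)$. Hence (iii) follows from (ii).
\end{proof}

Set $t:=\lceil d/2\rceil$ and $u:=d-t$, so that $t-1\leq u\leq t$. Let $(E_a,\ldots,E_1)$ be the bundles $\sW_\lambda\cU$ with $1\leq|\lambda|\leq u$, in the order of Theorem~\ref{thm:Efimov}(i). Let $(C_1,\ldots,C_s)$ be the bundles $\sS_{\lambda'}\cQ$ with $|\lambda|>u$, in the order of (D2).

\begin{proposition}\label{prop:Grassmann}
The sequence $(E_a,\ldots,E_1,\cO_X,C_1,\ldots,C_s)$ satisfies the hypotheses of Theorem~\ref{thm:criterion}.
\end{proposition}

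\begin{proof}
It is a full exceptional collection by (D2). Taking complements of partitions gives
\[
s=\#\{\lambda:|\lambda|\leq t-1\}\leq\#\{\lambda:|\lambda|\leq u\}=a+1.
\]

\smallskip\noindent\emph{Condition (a).}
The bundles $\cU^\vee$ and $\cQ$ are globally generated, and Schur functors preserve surjections of vector bundles. So the $E_i^\vee$ and the $C_j$ are globally generated. The vanishing of higher cohomology is Lemma~\ref{lem:amplitude}(i), where $\lambda$ or $\mu$ may be empty.

\smallskip\noindent\emph{Condition (b).}
Suppose that $\sW_\lambda\cU$ precedes $\sW_\mu\cU$, so that $|\lambda|\geq|\mu|$. By (D3) and Lemma~\ref{lem:basic}(iv),
\[
\Ar(\sW_\lambda\cU,\sW_\mu\cU)^\ast[-1]\simeq\Homb(\sW_{\mu'}\cQ,\sW_{\lambda'}\cQ)[\,|\mu|-|\lambda|\,]\geq0.
\]
Hence $\Ar(E_i,E_j)\leq1$. Lemma~\ref{lem:amplitude}(ii) gives $\Homb(E_i,E_j)\leq u\leq t$.

It remains to bound $E_i^\circ$. Let $Y\geq p$. By (D1) and Lemma~\ref{lem:basic}(ii), $L_{\cB_j}Y$ is built from $Y$ and the objects $\Homb(\sW_\mu\cU,Y)\otimes\sS_\mu\cU[1]$ with $|\mu|=j$. Hence $L_{\cB_j}Y\geq p-1$. If $E_i=\sW_\lambda\cU$, then by (D1) its dual object in our sequence is
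\[
E_i^\circ\simeq L_{\cB_u}\circ\cdots\circ L_{\cB_{|\lambda|+1}}(\sS_\lambda\cU).
\]
Therefore $E_i^\circ\geq|\lambda|-u\geq1-u=t-d+1$.

\smallskip\noindent\emph{Condition (c).}
Let $C_i=\sS_{\mu'}\cQ$ and $C_j=\sS_{\lambda'}\cQ$ with $i<j$, so that $|\lambda|\geq|\mu|>u$. By (D2) and Lemma~\ref{lem:basic}(iv),
\[
\Ar(C_i,C_j)^\ast[-1]\simeq\Homb(\sS_\lambda\cU,\sS_\mu\cU)[\,|\mu|-|\lambda|\,].
\]
By Lemma~\ref{lem:amplitude}(iii), the right-hand side lives in degrees between $|\lambda|-|\mu|\geq0$ and $d-|\mu|\leq t-1$. Hence $2-t\leq\Ar(C_i,C_j)\leq1$.
\end{proof}

\begin{example}
On $\Gr(2,4)$ we have $t=2$, and the initial collection is
\[
\big(\Lambda^2\cU,\ \sW_{(2)}\cU,\ \cU,\ \cO,\ \cQ(1),\ \cO(2)\big).
\]
In characteristic $2$, the group $\Ext^1(\Lambda^2\cU,\sW_{(2)}\cU)$ is nonzero. The first two bundles produced by the construction, $G_0$ and $C_3$, have ranks $21$ and $70$. In general the ranks grow very quickly.
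\end{example}

\section{Proof of Theorem~\ref{thm:main}}

Let $Y$ be smooth and projective over $\bbZ$. We call a sequence of vector bundles $N_i$ on $Y$ a full strong exceptional collection if it becomes one over every field. In that case, all derived fibers of the perfect complex $\mathrm{RHom}(N_i,N_j)$ live in degree zero. So this complex is a free abelian group placed in degree zero, and its formation commutes with base change.

\subsection*{Grassmannians}
The bundles of Proposition~\ref{prop:Grassmann} are defined over $\bbZ$ and are $GL_n$-equivariant. The bundle indexed by $\lambda$ has central weight $|\lambda|$. Carry out the mutations of \S\ref{sec:sliding} on equivariant perfect complexes over $\Gr(m,n)_\bbZ$, using the formula
\[
R_AF:=\mathrm{cone}\big(F\too\mathrm{RHom}(F,A)^\vee\otimes_\bbZ A\big)[-1].
\]
Here $\mathrm{RHom}(F,A)$ is regarded as a complex of representations of $GL_n$. This operation commutes with base change to any field and with forgetting the equivariant structure. If $F$ and $A$ have central weights, then $R_AF$ has the same central weight as $F$.

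The sequence of mutations does not depend on the field. By Theorem~\ref{thm:criterion} and Proposition~\ref{prop:Grassmann}, the resulting complexes form a full strong exceptional collection of vector bundles over every field. In particular all their derived fibers live in degree zero, so they are vector bundles on $\Gr(m,n)_\bbZ$. Their central weights are the numbers $|\lambda|$. This proves Theorem~\ref{thm:main} for Grassmannians.

\subsection*{Flag varieties}
The passage to flag bundles uses a standard twisting argument; compare \cite{CDM}.

\begin{lemma}\label{lem:fibration}
Work over $\bbZ$ or over a field. Let $Y$ be smooth and projective, with an ample line bundle $\cL$ and a full strong exceptional collection of vector bundles $(N_i)$. Let $\cF'$ be a flag variety of $GL_m$, with a full strong exceptional collection of equivariant vector bundles $(M_j)$. Given a vector bundle of rank $m$ on $Y$, let $\pi:Z\to Y$ be the associated bundle with fiber $\cF'$, and let $\cM_j$ be the vector bundle on $Z$ associated to $M_j$.

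For $e\gg0$, the bundles
\[
\pi^\ast(N_i\otimes\cL^{\otimes ej})\otimes\cM_j,
\]
ordered first by $j$ and then by $i$, form a full strong exceptional collection on $Z$.
\end{lemma}

\begin{proof}
The complex $\mathcal H_{jj'}:=\mathrm R\pi_\ast(\cM_j^\vee\otimes\cM_{j'})$ is the vector bundle associated to the representation $\Hom(M_j,M_{j'})$. It is zero for $j>j'$, and it is $\cO_Y$ for $j=j'$. The derived $\Hom$ from the bundle with indices $(i,j)$ to the bundle with indices $(i',j')$ is
\[
\mathrm R\Gamma\big(Y,\ N_i^\vee\otimes N_{i'}\otimes\mathcal H_{jj'}\otimes\cL^{\otimes e(j'-j)}\big).
\]
It vanishes for $j>j'$, and it equals $\mathrm{RHom}(N_i,N_{i'})$ for $j=j'$. For $j<j'$ and $e\gg0$, it lives in degree zero by Serre vanishing. Over $\bbZ$ it is then torsion-free, so it stays in degree zero after base change. Hence the collection is strong and exceptional.

Fullness is checked over a field. Suppose that $F$ is right orthogonal to the collection. Since $(N_i)$ is full, $\mathrm R\pi_\ast(\cM_j^\vee\otimes F)=0$ for all $j$. Since $(M_j)$ is full, the derived restriction of $F$ to every fiber of $\pi$ vanishes. Hence $F=0$.
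\end{proof}

Let now $\cF$ be the variety of flags of subspaces of dimensions $m_1<\cdots<m_r<n$, with $r\geq2$. It is the bundle of flags of dimensions $m_1<\cdots<m_{r-1}$ in the tautological subbundle on $Y:=\Gr(m_r,n)$. We argue by induction on $r$, and apply Lemma~\ref{lem:fibration} over $\bbZ$ with $\cL:=\omega_Y^{-1}$.

The resulting bundles are $GL_n$-equivariant. Since $\cL$ has central weight zero, the bundle with indices $(i,j)$ has as central weight the sum of those of $N_i$ and $M_j$. The polynomial $\sum_jb_jq^j$ of $\cF$ is the product of the corresponding polynomials of the base and of the fiber. So each weight occurs the stated number of times. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection*{Proof of Theorem~\ref{thm:quiver}}
Let $(N_i)$ be the collection over $\bbZ$ given by Theorem~\ref{thm:main}, and let $\Lambda:=\End(\bigoplus_iN_i)$. Let $\Gamma$ have one vertex for each $i$ and, for $i<j$, one arrow for each element of a basis of $\Hom(N_i,N_j)$. Then $\Lambda$ is a quotient of $\bbZ\Gamma$ and is free as an abelian group. The algebra $\Lambda\otimes k$ is the endomorphism algebra of a tilting bundle on $\cF_k$, which gives the equivalence \cite{Bondal}. The entries of its Cartan matrix are the ranks of the groups $\Hom(N_i,N_j)$. \qed

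\subsection*{Proof of Theorem~\ref{thm:bundles}}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:fibration}. \qed

\section{Proof of Theorem~\ref{thm:twisted}}

Let $V:=k^n$. Let $(N_i)$ be the collection of Theorem~\ref{thm:main}, and let $j(i)$ be the central weight of $N_i$. The center of $GL_n$ acts trivially on $N_i^\vee\otimes V^{\otimes j(i)}$. So this bundle is $PGL_n$-equivariant, and twisting by $\gamma$ turns it into a vector bundle $\cT_i$ on ${}_\gamma\cF$. Set $\cT:=\bigoplus_i\cT_i$ and $B:=\End(\cT)$.

Since $\End(N_i)=k$, there is an isomorphism of $PGL_n$-algebras
\[
\End(N_i^\vee\otimes V^{\otimes j(i)})\simeq\End(V)^{\otimes j(i)}.
\]
By Galois descent, $\End(\cT_i)\simeq A_\gamma^{\otimes j(i)}$.

Over $k_{\mathrm{sep}}$, the bundle $\cT_i$ becomes a nonzero direct sum of copies of $N_i^\vee$. The bundles $N_i^\vee$, taken in reverse order, form a full strong exceptional collection. By flat base change, it follows that:
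\begin{itemize}
\item[(i)] $\Ext^p(\cT,\cT)=0$ for $p\neq0$;
\item[(ii)] $\Hom(\cT_i,\cT_{i'})=0$ for $i<i'$;
\item[(iii)] a complex $F$ of quasi-coherent sheaves with $\mathrm{RHom}(\cT,F)=0$ is zero.
\end{itemize}
By (i) and (iii), $\cT$ is a tilting bundle. It therefore induces a derived Morita equivalence between ${}_\gamma\cF$ and $B$; see \cite{Keller}. By (ii), the algebra $B$ is triangular, with diagonal entries $A_\gamma^{\otimes j(i)}$. By Theorem~\ref{thm:main}(i), the entry $A_\gamma^{\otimes j}$ occurs $b_j$ times. \qed

\begin{thebibliography}{99}

\bibitem{ABW} K.~Akin, D.~Buchsbaum and J.~Weyman, \emph{Schur functors and Schur complexes}. Adv. Math. \textbf{44} (1982), 207--278.

\bibitem{AS} A.~Ananyevskiy and A.~Samokhin, \emph{Semiorthogonal decompositions for families of twisted flag varieties}. arXiv:2609.05203.

\bibitem{Blunk} M.~Blunk, \emph{A derived equivalence for some twisted projective homogeneous varieties}. arXiv:1204.0537.

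\bibitem{Bondal} A.~Bondal, \emph{Representations of associative algebras and coherent sheaves}. Math. USSR-Izv. \textbf{34} (1990), 23--42.

\bibitem{BK} A.~Bondal and M.~Kapranov, \emph{Representable functors, Serre functors, and mutations}. Math. USSR-Izv. \textbf{35} (1990), 519--541.

\bibitem{BP} A.~Bondal and A.~Polishchuk, \emph{Homological properties of associative algebras: the method of helices}. Russian Acad. Sci. Izv. Math. \textbf{42} (1994), 219--260.

\bibitem{BLV} R.-O.~Buchweitz, G.~Leuschke and M.~Van den Bergh, \emph{On the derived category of Grassmannians in arbitrary characteristic}. Compos. Math. \textbf{151} (2015), 1242--1264.

\bibitem{CDM} L.~Costa, S.~Di Rocco and R.~M.~Mir\'o-Roig, \emph{Derived category of fibrations}. Math. Res. Lett. \textbf{18} (2011), 425--432.

\bibitem{Efimov} A.~Efimov, \emph{Derived categories of Grassmannians over integers and modular representation theory}. Adv. Math. \textbf{304} (2017), 179--226.

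\bibitem{HP} L.~Hille and M.~Perling, \emph{Tilting bundles on rational surfaces and quasi-hereditary algebras}. Ann. Inst. Fourier \textbf{64} (2014), 625--644.

\bibitem{Jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition. American Mathematical Society, 2003.

\bibitem{Kaneda} M.~Kaneda, \emph{Kapranov's tilting sheaf on the Grassmannian in positive characteristic}. Algebr. Represent. Theory \textbf{11} (2008), 347--354.

\bibitem{Kap84} M.~Kapranov, \emph{On the derived category of coherent sheaves on Grassmann manifolds}. Math. USSR-Izv. \textbf{24} (1985), 183--192.

\bibitem{Kap88} M.~Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}. Invent. Math. \textbf{92} (1988), 479--508.

\bibitem{Keller} B.~Keller, \emph{On differential graded categories}. International Congress of Mathematicians (Madrid), Vol.~II, 151--190. Eur. Math. Soc., 2006.

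\bibitem{KP} A.~Kuznetsov and A.~Polishchuk, \emph{Exceptional collections on isotropic Grassmannians}. J. Eur. Math. Soc. \textbf{18} (2016), 507--574.

\bibitem{LSW} M.~Levine, V.~Srinivas and J.~Weyman, \emph{$K$-theory of twisted Grassmannians}. $K$-Theory \textbf{3} (1989), 99--121.

\bibitem{Panin} I.~Panin, \emph{On the algebraic $K$-theory of twisted flag varieties}. $K$-Theory \textbf{8} (1994), 541--585.

\bibitem{SvdK} A.~Samokhin and W.~van der Kallen, \emph{Highest weight category structures on $\mathrm{rep}(B)$ and full exceptional collections on generalized flag varieties over $\bbZ$}. arXiv:2407.13653.

\bibitem{Tabuada} G.~Tabuada, \emph{Additive invariants of toric and twisted projective homogeneous varieties via noncommutative motives}. J. Algebra \textbf{417} (2014), 15--38.

\end{thebibliography}

\end{document}
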